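\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\def\rr{{\mathbb R}}
\def\ga{\gamma}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\si{\sigma}
\def\cd{\cdot}
\def\ls{\lesssim}
\def\graph{{\rm graph}\, }
\def\cG{{\cal G}}
\def\cP{{\cal P}}
\def\cV{{\cal V}}
\def\mm{{\bf m}}

\begin{document}
\title{Graph-null sets in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A set $A\subset\rr^{n+1}$ is {\it graph-null} if $A+\graph g$ has measure zero
for some $g\colon[0,1]^n\to\rr$. We determine the connected real analytic
submanifolds with this property, in every dimension and codimension. They are
exactly those having a graph-null projection to the plane.

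The same obstruction governs sums with arbitrary sets. If every linear
projection of such a manifold $A\subset\rr^d$ to the plane has positive area,
then there is an $\ep>0$ such that $A+E$ has positive measure for every Borel
set $E$ with $\dim E>d-1-\ep$. Otherwise even ${\cal H}^{d-1}(E)>0$ is not
sufficient. We prove the corresponding dichotomy for every analytic family of
linear projections. The main tool is an uncertainty principle for sparse sets.
\end{abstract}

\section{Introduction and main results}\label{s1}

Laczkovich and M\'ath\'e \cite{LM} call a plane set $A$ {\it graph-null} if
$A+\graph g$ has area zero for a suitable $g\colon[0,1]\to\rr$. They show that
for compact sets this is equivalent to a Kakeya needle property for
translations, and they investigate which curves are graph-null. For smooth
curves the answer comes from a construction of Sawyer \cite{S}; see
\cite[Theorem 1.5 and Corollary 1.6]{LM}:
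\begin{enumerate}
\item[(S)] {\it There is a Borel function $\phi\colon\rr\to\rr$ such that
$B+\graph\phi$ has area zero whenever $B$ can be covered by countably many
graphs of $C^1$ functions.}
\end{enumerate}

In this paper we study the question in higher dimensions. Throughout, $\la_d$
is Lebesgue outer measure in $\rr^d$, and $\dim$ is Hausdorff dimension.

\begin{defin}
A set $A\subset\rr^n\times\rr$ is {\it graph-null} if
$\la_{n+1}(A+\graph g)=0$ for some $g\colon[0,1]^n\to\rr$. A {\it shadow} of
$A$ is its image in the plane under a map
$$L(x,y)=(a\cd x,\ y-b\cd x)\qquad(a,b\in\rr^n,\ a\ne0).$$
\end{defin}

Smoothness is no longer sufficient. The cone $y=|x|$ in $\rr^3$ is not
graph-null, since by the theorem of Bourgain \cite{B} and Marstrand \cite{Mar}
a null set cannot contain circles whose centres form a set of positive outer
measure.

On the other hand, {\it if a shadow $L(A)$ is graph-null, then so is $A$.}
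Indeed, suppose that $L(A)+\graph h$ is null. Extend $h$ to $\rr$ so that the
new graph is covered by countably many translates of the old one, and put
$g(x)=b\cd x+h(a\cd x)$. Then $L$ maps $A+\graph g$ into the null set
$L(A)+\graph h$, so $A+\graph g$ is null.

Our first result says that there are no other analytic examples. Submanifolds
may have any dimension and need not be closed.

\begin{theorem}\label{t1}
Let $A$ be a connected real analytic submanifold of $\rr^{n+1}$. The following
are equivalent.
\begin{enumerate}[{\rm (i)}]
\item $A$ is graph-null.
\item The infimum of $\la_{n+1}(A+\graph g)$ over all
$g\colon[0,1]^n\to\rr$ is zero.
\item Some shadow of $A$ is graph-null.
\item Some shadow of $A$ has area zero and contains no vertical segment.
\end{enumerate}
If these conditions fail, then there is a $c>0$ such that
$\la_{n+1}(A+\graph g)\ge c\,\la_n(X)$ for every $X\subset\rr^n$ and every
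$g\colon X\to\rr$.
\end{theorem}

\begin{cor}
Let $f$ be real analytic on a convex open subset of $\rr^n$. Then $\graph f$
is graph-null if and only if $f(x)=h(a\cd x)+b\cd x$ for some $a,b\in\rr^n$
and some function $h$ of one variable.
\end{cor}
\begin{proof}
If $f$ has this form, then we may assume $a\ne 0$, and the shadow given by
$a,b$ is the graph of an analytic function. Conversely, if this shadow has
area zero, then $\nabla f-b$ is everywhere parallel to $a$. Hence
$f(x)-b\cd x$ is constant on each of the convex sets $a\cd x={\rm const}$.
\end{proof}

Graphs over a hyperplane have dimension at least $d-1$ in $\rr^d$. Once the
planar obstruction is absent in every direction, they can be replaced by
arbitrary sets of a smaller dimension.

\begin{theorem}\label{t2}
Let $A$ be a connected real analytic submanifold of $\rr^d$, $d\ge2$.
\begin{enumerate}[{\rm (i)}]
\item Suppose that $\la_2(L(A))>0$ for every linear surjection
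$L\colon\rr^d\to\rr^2$. Then there is an $\ep>0$ such that $\la_d(A+E)>0$ for
every Borel set $E$ with $\dim E>d-1-\ep$.
\item Otherwise there is a Borel set $E$ with ${\cal H}^{d-1}(E)>0$ and
$\la_d(A+E)=0$.
\end{enumerate}
\end{theorem}

The next theorem is the analogous statement for restricted families of
projections. The kernels take the place of the tangent spaces of $A$, and they
are not required to be tangent to any manifold.

\begin{theorem}\label{t3}
Let $U\subset\rr^j$ be open and connected, let $d\ge 2$, and let
$\pi_a\colon\rr^d\to\rr^k$ be linear surjections depending analytically on
$a\in U$.
\begin{enumerate}[{\rm (i)}]
\item Suppose that for every linear surjection $L\colon\rr^d\to\rr^2$ there is
an $a$ with $L(\ker\pi_a)=\rr^2$. Then there is an $\ep>0$ such that every
Borel set $E$ with $\dim E>d-1-\ep$ satisfies $\la_k(\pi_aE)>0$ for a.e.\ $a$.
\item Otherwise there is a compact set $E$ with ${\cal H}^{d-1}(E)>0$ such that
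$\la_k(\pi_aE)=0$ for a.e.\ $a$.
\end{enumerate}
\end{theorem}

Theorem \ref{t1} is proved in Section \ref{s3}, and Theorems \ref{t2} and
\ref{t3} in Section \ref{s4}.

\begin{remarks}
1. Wisewell \cite{Wi} extended Sawyer's construction to families of surfaces
with sufficiently few parameters. The analytic families of {\it plane} curves
that give rise to null sets of Nikodym type were classified by Chang, Chen,
Guo, Shen, Yang and Zahl \cite{CCG}; see also \cite{CG,Z}. The main difficulty
in our theorems is high codimension. There the problem cannot be reduced to
plane curves by taking sections, and the Fourier transform of a measure on $A$
may decay at an arbitrarily small power rate.

2. For a nondegenerate curve $A$, the condition $\dim E>d-1$ implies
$\la_d(A+E)>0$; see \cite{KLO,HKLO}. For cones over nondegenerate curves
$\dim E>d-2$ suffices, by the local smoothing estimates of Wolff \cite{W} and
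of Ko, Lee and Oh \cite{KLO}. Further results under nondegeneracy assumptions
can be found in \cite{PS,GOS,HK}. Gan, Guo and Wang \cite{GGW} proved a sharp
projection theorem for the osculating spaces of a nondegenerate curve. Our
$\ep$ is small and we do not optimize it. What is new in Theorems \ref{t2} and
\ref{t3} is that they apply to all analytic manifolds and families, and decide
exactly when the threshold lies below $d-1$.
\end{remarks}

All three theorems rest on the following uncertainty principle. Roughly, a
sparse set carries a field of directions, and a function with frequencies near
a variety can concentrate on the set only if the variety is flat in those
directions. The {\it spectrum} of a function is the support of its Fourier
transform, and $\partial_\nu$ is the derivative in the direction $\nu$.

\begin{theorem}\label{t4}
For $d\ge2$ and $K\ge1$ there are $c,C>0$ such that the following holds for
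$R\ge C$. Let $E\subset\rr^d$ be measurable, and suppose that every dyadic
cube of side $r\in[R^c,R]$ contains at most $r^{d-1/2}$ unit dyadic cubes
meeting $E$. Then there is a measurable field $\nu$ of unit vectors on $E$
with the following property.

Let $P\colon\rr^d\to\rr$ be smooth, with all partial derivatives of order at
most $K+2$ bounded by $1$. Let $\Xi$ be a compact set on which $|P|\le1/R$,
and let $E'\subset E$ be a measurable set such that
\begin{equation}\label{e1}
\max_{0\le k\le K}|\partial_{\nu(z)}^kP(\xi)|\ge R^{-c}
\qquad(z\in E',\ \xi\in\Xi).
\end{equation}
Then $\|u\|_{L^2(E')}\le CR^{-c}\|u\|_2$ for every $u\in L^2$ with spectrum in
$\Xi$.
\end{theorem}

It is essential that $\nu$ depends only on $E$. The directions come from
Guth's use of the ham sandwich theorem in \cite{G}. Related estimates are the
fractal uncertainty principle of Bourgain and Dyatlov \cite{BD} and, for the
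paraboloid, the fractal restriction theorem of Du and Zhang \cite{DZ}. We prove
Theorem \ref{t4} in Section \ref{s2}.

We do not know the exact threshold in Theorem \ref{t2}. If $A$ has positive
codimension, let $s(A)$ be the least dimension of $L(A)$, where $L$ runs
through the linear surjections $\rr^d\to\rr^k$ $(1\le k\le d)$ with
$\la_k(L(A))=0$. By Theorem \ref{t2}, the threshold is below $d-1$ exactly
when $s(A)\ge2$.

{\it Does $\dim E>d-s(A)$ imply $\la_d(A+E)>0$ for every Borel set $E$?}

\section{Proof of Theorem \ref{t4}}\label{s2}

We write $X\ls Y$ if $X\le CY$ for a constant $C$; in this section $C$ depends
only on $d$ and $K$. The Fourier multiplier with symbol $m$ is denoted by
$m(D)$, where $D=-i\nabla$. The first lemma is essentially contained in
\cite{G}.

\begin{lemma}\label{l1}
Given at most $m$ unit dyadic cubes $Q$, there are unit vectors $\nu_Q$ such
that $\sum_{Q\cap\ell\ne\emptyset}|\nu_Q\cd v|\ls m^{1/d}$ for every line
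$\ell$ with unit direction vector $v$.
\end{lemma}
\begin{proof}
By the Stone--Tukey theorem \cite{ST}, there is a nonzero polynomial $p$ of
degree $\ls m^{1/d}$ such that $\{p>0\}$ contains exactly half of the volume
of each cube. Let $g$ be the indicator function of $\{p>0\}$, and let
$\|v\|_Q$ be the total variation of the measure $\partial_vg$ in the interior
of $Q$. This is a seminorm in $v$. For a unit vector $v$ it equals the
integral, over the lines parallel to $v$, of the number of jumps of $g$ inside
$Q$. A line contains at most $\deg p$ jumps, and the cubes meeting $\ell$ lie
within distance $\sqrt d$ of $\ell$. Hence
$\sum_{Q\cap\ell\ne\emptyset}\|v\|_Q\ls m^{1/d}$.

By the Poincar\'e inequality, $\|e\|_Q\gtrsim1$ for some coordinate vector
$e$. The Hahn--Banach theorem gives a vector $\nu$ with $\nu\cd e=\|e\|_Q$ and
$|\nu\cd v|\le\|v\|_Q$ for all $v$. Then $|\nu|\gtrsim 1$, and we take
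$\nu_Q=\nu/|\nu|$.
\end{proof}

Fix a real even Schwartz function $\psi$ with spectrum in the unit ball such
that $\psi(y)\ge1$ for $|y|\le2\sqrt d$. Put $\psi_{z,r}(y)=\psi((y-z)/r)$ and
$\alpha=1/(6d)$. The next lemma says that after localizing to a sparse family
of cubes, an approximate solution of $P(D)u=0$ also approximately solves the
differentiated equation.

\begin{lemma}\label{l2}
Let $r\ge2$ be a power of $2$, and let $\cG$ be a family of dyadic cubes of
side $r$, at most $r^{d-1/4}$ of which lie in any dyadic cube of side $r^2$.
There are unit vectors $\nu_Q$ $(Q\in\cG)$ with the following property. Let
$u\in L^2$, and let $\cP$ be a family of $O(1)$ real functions whose
derivatives of order at most $2$ are $O(1)$. Then there are points $z_Q\in Q$
such that the functions $u_Q=\psi_{z_Q,r}\,u$ satisfy
\begin{equation}\label{e2}
\begin{split}
\sum_{Q\in\cG}\sum_{P\in\cP}\Big(\|P(D)u_Q\|_2^2&+
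\|(\partial_{\nu_Q}P)(D)u_Q\|_2^2\Big)\\
&\ls r^{-\alpha}\|u\|_2^2+r^4\sum_{P\in\cP}\|P(D)u\|_2^2 .
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
We obtain the $\nu_Q$ by applying Lemma \ref{l1}, rescaled, in each dyadic
cube of side $r^2$. Choose $z_Q$ so that the contribution of $Q$ to the left
side of \eqref{e2} is at most its mean value over $z_Q\in Q$.

Put $h_\xi=\widehat\psi(r(D-\xi))u$. Then
$$|\widehat{\psi_{z,r}u}(\xi)|=r^d|h_\xi(z)|,\qquad
r^d\int\|h_\xi\|_2^2\,d\xi={\rm const}\cd\|u\|_2^2,$$
and the second identity also holds for $P(D)h_\xi$ and $P(D)u$. By
Plancherel's theorem it is therefore enough to prove, for fixed $\xi$ and $P$,
with $h=h_\xi$ and $v=\nabla P(\xi)$, that
\begin{equation}\label{e3}
|P(\xi)|^2\|h\|_2^2+\sum_{Q\in\cG}|\nu_Q\cd v|^2\int_Q|h|^2
\ls r^{-\alpha}\|h\|_2^2+r^4\|P(D)h\|_2^2 .
\end{equation}
The spectrum of $h$ lies within $1/r$ of $\xi$. Thus
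$|P(\xi)|\,\|h\|_2\ls\|P(D)h\|_2+r^{-1}\|h\|_2$, which settles the first term.

For the second term we may assume $v\ne0$. By Taylor's formula,
$$\|(P(\xi)+v\cd(D-\xi))h\|_2\ls\delta:=\|P(D)h\|_2+r^{-2}\|h\|_2 .$$
Since $|e^{i\theta}-1|\le|\theta|$, the function $h(\cd+tv)$ differs from a
unimodular multiple of $h$ by $O(|t|\delta)$ in $L^2$. Let $\omega$ be equal
to $|\nu_Q\cd v|$ on $Q\in\cG$, and to zero elsewhere. As $\omega\ls1$, we get
$$\int\omega^2|h|^2\ls\int\omega(z-tv)|h(z)|^2\,dz+t^2\delta^2 .$$
We average this over $0\le t\le T=r^{2-\alpha/2}$. The segment traced by
$z-tv$ meets $O(1)$ dyadic cubes of side $r^2$, and spends time $O(r/|v|)$ in
each $Q$. Hence $\int_0^T\omega(z-tv)\,dt\ls r\cd r^{1-1/(4d)}=Tr^{-\alpha}$ by
Lemma \ref{l1}. Also $T^2\delta^2\ls r^4\|P(D)h\|_2^2+r^{-\alpha}\|h\|_2^2$.
This proves \eqref{e3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Let $l\ge4d$ be a power of $2$, and put $M=Kd+1$, $c_1=(60dl)^{-M}$ and
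$c=\alpha c_1/4$. We use the scales ${\cal R}=\{2^{2^j}\colon j\ge0\}$.

For a dyadic cube $Q$, let $\delta(Q)$ be the proportion of its unit subcubes
that meet $E$. A cube $Q$ of side $r\in{\cal R}$ is called {\it heavy} if
$\delta(Q)>0$ and $\delta(Q)\ge r^{1/4}\delta(Q^+)$, where $Q^+\supset Q$ is
the dyadic cube of side $r^2$. Each $Q^+$ contains at most $r^{d-1/4}$ heavy
cubes of side $r$. So Lemma \ref{l2} assigns a vector $\nu_Q$ to every heavy
cube.

Let $z\in E$, $r\in{\cal R}$, $R^c\le r$ and $r^l\le R$. Then one of the
dyadic cubes of sides $r,r^2,r^4,\ldots,r^{l/2}$ containing $z$ is heavy.
Otherwise the first of them would satisfy
$\delta(Q)\le r^{(l-1)/4}\cd r^{-l/2}<r^{-d}$, which is impossible because it
meets $E$.

Put $a_0=R$, and let $a_i$ be the largest element of ${\cal R}$ with
$a_i^{30dl}\le a_{i-1}$. Then $a_M\ge R^{c_1}$. Applying the previous paragraph
with $r=a_i$, we attach to each $z\in E$ heavy cubes
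$Q_1\supset\ldots\supset Q_M\ni z$ whose sides $r_i$ satisfy
\begin{equation}\label{e4}
r_i^5\le r_{i-1}^\alpha\quad(1\le i\le M,\ r_0=R),\qquad r_M\ge R^{c_1}.
\end{equation}
We make the same choice for all points of $E$ in a unit dyadic cube.

Next we define $\nu(z)$. Among $\nu_{Q_1},\ldots,\nu_{Q_M}$ choose a basis of
their span which spans a parallelepiped of maximal volume. Remove it from the
list, and repeat this with the remaining vectors, $K$ times in all. Since
$M>Kd$, some vector is left, and we call it $\nu(z)$. By Cramer's rule, it is a
linear combination of each of the $K$ bases, with coefficients at most $1$ in
absolute value. Write $\partial_I=\prod_{i\in I}\partial_{\nu_{Q_i}}$ for
$I\subset\{1,\ldots,M\}$. Expanding each factor of $\partial_{\nu(z)}^k$ in a
different basis, we see that \eqref{e1} implies
\begin{equation}\label{e5}
\max_{|I|\le K}|\partial_IP(\xi)|\ge d^{-K}R^{-c}\qquad(z\in E',\ \xi\in\Xi).
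\end{equation}

There are $O(1)$ possible sequences $(r_1,\ldots,r_M)$. Splitting $E'$, we may
assume that this sequence is the same for all $z\in E'$. Let $\cG_i$ be the
family of the cubes $Q_i$ attached to the points of $E'$, and let
$\cG_0=\{\rr^d\}$. A cube $Q\in\cG_i$ determines its ancestors
$Q_1,\ldots,Q_i=Q$. Put
$$\cP_Q=\{\partial_IP\colon I\subset\{1,\ldots,i\},\ |I|\le K\}.$$
Assume $\|u\|_2=1$, and set $u_{\rr^d}=u$. If $Q'\in\cG_{i-1}$ and $u_{Q'}$ has
been defined, apply Lemma \ref{l2} to $u_{Q'}$ and $\cP_{Q'}$. This defines
$u_Q=\psi_{z_Q,r_i}u_{Q'}$ for the cubes $Q\in\cG_i$ contained in $Q'$. Since
$\sum_Q\psi_{z_Q,r_i}^2\ls1$, we have $\sum_{Q\in\cG_i}\|u_Q\|_2^2\ls1$ for
every $i$. Let
$$e_i=\sum_{Q\in\cG_i}\ \sum_{\widetilde P\in\cP_Q}\|\widetilde P(D)u_Q\|_2^2 .$$
Then $e_0\le R^{-2}$, and $e_i\ls r_i^{-\alpha}+r_i^4e_{i-1}$ by \eqref{e2}.
Now \eqref{e4} gives $e_i\ls r_i^{-\alpha}$ by induction.

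If $Q\in\cG_M$, then $|u|\le|u_Q|$ on $Q$, and the spectrum of $u_Q$ is within
$MR^{-c_1}$ of $\Xi$. For large $R$, the bound \eqref{e5} remains true on this
spectrum up to a factor $2$. By Plancherel's theorem,
$$\int_{E'}|u|^2\le\sum_{Q\in\cG_M}\|u_Q\|_2^2\ls R^{2c}e_M
\ls R^{2c-\alpha c_1}=R^{-2c}.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s3}

At frequency $N$, averaging over a curve gains a factor $N^{-1/p}$ in $L^p$.
Taking a supremum in the vertical direction loses $N^{1/p}$, so we need a small
additional gain. It comes from decoupling when the second derivative of the
phase is small (Lemma \ref{l3}), and from Theorem \ref{t4} otherwise (Lemma
\ref{l4}).

Fix a smooth even function $\beta\colon\rr\to[0,1]$ which equals $1$ on
$[-1,1]$ and is supported in $[-2,2]$. The operator $\beta(v\cd D+s)$ is
convolution with a measure on the line $\rr v$. It is bounded on every $L^p$
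uniformly in $v\in\rr^d$ and $s\in\rr$, and the same is true for any other
test function in place of $\beta$. We put
$\Delta_N=\beta(|D|/N)-\beta(2|D|/N)$ for $N=2,4,8,\ldots$.

We use van der Corput's estimates \cite[Chapter VIII]{St}, and the decoupling
theorem of Bourgain, Demeter and Guth \cite{BDG} in the following form. (See
\cite{GLYZ} for the version with boxes; exponents above $m(m+1)$ follow by
interpolation with $p=\infty$.) Let $m\ge2$, $p\ge m(m+1)$, $C\ge 1$ and
$\mm(t)=((-t)^m/m!,\ldots,(-t)^2/2,-t)$. If $F_j\in L^p(\rr^m)$ has spectrum
in the box
\begin{equation}\label{e6}
\mm(j\rho)+\sum_{r=1}^m[-C\rho^r,C\rho^r]\,\mm^{(r)}(j\rho)\qquad(|j|\le1/\rho),
\end{equation}
then, with a constant depending only on $m,p,C$,
\begin{equation}\label{e7}
\Big\|\sum_jF_j\Big\|_p^p\ls\rho^{-p+1+m(m+1)/2-1/4}\sum_j\|F_j\|_p^p .
\end{equation}
This remains true for functions on $\rr^d$ whose spectra are mapped into these
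boxes by a linear map $\xi\mapsto(\xi\cd v_1,\ldots,\xi\cd v_m)$. Indeed, apply
\eqref{e7} to $y\mapsto F_j(x+\sum y_iv_i)$, multiplied by a fixed Schwartz
function with sufficiently small spectrum, and integrate in $x$.

The proof of the next lemma follows the inductive scheme of Ko, Lee and Oh
\cite{KLO}, which builds on \cite{PS}. For $\Lambda=\infty$, part (a) is a
version of their theorem. We need the extra factor involving $\Lambda/N$.

\begin{lemma}\label{l3}
Let $2\le k\le K$, $p\ge K^2$, $B\ge2$, $N>0$ and
$N^{2/3}/B\le\Lambda\le\infty$. Let $\ga\colon[-2,2]\to\rr^d$ be smooth, and
let $\Omega\subset\rr^d$ be a compact set such that for $\xi\in\Omega$ and
$|t|\le2$,
\begin{equation}\label{e8}
\max_{1\le i\le K+1}|\xi\cd\ga^{(i)}(t)|\le BN,\qquad
\max_{1\le i\le k}|\xi\cd\ga^{(i)}(t)|\ge N/B .
\end{equation}
Let $\chi$ be a real $C^1$ function supported in $[-1,1]$ with
$|\chi|,|\chi'|\le1$. Put
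$$S_t=\chi(t)\beta(\ga''(t)\cd D/\Lambda),\qquad
\omega=N^{-1}\min(1,\Lambda/N)^{1/2}.$$
If $f$ and $f_t$ have spectrum in $\Omega$, then
\begin{enumerate}[{\rm (a)}]
\item $\big\|\int(S_tf)(\cd+\ga(t))\,dt\big\|_p^p\ls\omega\,\|f\|_p^p$,
\item $\big\|\int S_t\beta(\ga'(t)\cd D)f_t\,dt\big\|_p^p
\ls\omega\int_{-1}^1\|f_t\|_p^p\,dt$.
\end{enumerate}
The constants depend only on $d,K,p,B$.
\end{lemma}
\begin{proof}
Both operators are bounded on every $L^p$, so the claim is trivial for
$N\ls1$. We use induction on $k$, and write $q(t)=\xi\cd\ga(t)/N$.

{\it The case $k=2$.} The set $\Omega$ lies in a symmetric convex body on which
$q',q'',q'''$ are bounded by $B$. By John's ellipsoid theorem, there is a
multiplier $\zeta$ which equals $1$ on this body, is supported in its
$2\sqrt d$-fold dilate, and whose kernel has $L^1$ norm $O(1)$. We insert into
the symbols the factor
$$\zeta(\xi)\big(1-\beta(4Bq'(t))\beta(4Bq''(t))\big),$$
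which equals $1$ on $\Omega$. The new operators are defined for all functions
and are bounded on $L^\infty$. By interpolation, it is enough to show that
their $L^2$ norms are $O(\omega^{1/2})$. On the support of the amplitude,
$q',q'',q'''$ are bounded and $\max(|q'|,|q''|)\ge1/(4B)$.

Consider (a). If $\Lambda\ge N/(16B)$, then the amplitude has a bounded
$t$-derivative. Splitting $[-1,1]$ into $O(1)$ intervals and applying van der
Corput's lemma, we find that the multiplier is $O(N^{-1/2})$. If
$\Lambda<N/(16B)$, then $|q'|\ge1/(4B)$ on the support. One integration by
parts gives the bound $O(1/\Lambda)$, and $\Lambda^{-2}\ls\omega$ because
$\Lambda\gtrsim N^{2/3}$.

In (b), by the Cauchy--Schwarz inequality, the square of the $L^2$ norm is at
most a constant times the supremum over $\xi$ of the measure of the
$t$-support. There $|q'|\le2/N$, and so $|q''|\ge1/(4B)$ if $N$ is large. Thus
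the support has measure $O(1/N)$, and it is empty if $\Lambda<N/(16B)$.

{\it Splitting and rescaling.} Let $k\ge3$. Put $e=0$ in case (a) and $e=1$ in
case (b). Suppose that $\chi$ is supported in $[t_0-h,t_0+h]$, where
$|t_0|\le1$ and $h\le1/2$. The substitution $t=t_0+hu$ turns our operator into
$h$ times an operator of the same form, with
$$\ga_h(u)=h^{-e}\ga(t_0+hu),\qquad\Lambda_h=h^{2-e}\Lambda .$$
Put $N_h=h^{k-e}N$. Since $k\ge3$, we have $\Lambda_h\ge N_h^{2/3}/B$, and the
new value of $\omega$ is at most $h^{-(k-e)-(k-2)/2}\omega$. The new phase is
$q_h(u)=h^{-k}q(t_0+hu)$.

Suppose that $|q^{(k)}|\le H$ for $\xi\in\Omega$, where $H\ge1$. Let
$M(u)=\max_{1\le i<k}|q_h^{(i)}(u)|$. By Taylor's formula,
$M(u)\le8\max(M(v),H)$ whenever $|u-v|\le2$. We split the input by the
multiplier $Z$ with symbol
$$\prod_{1\le i<k}\beta\big(q_h^{(i)}(0)/(10H)\big).$$
On the support of $1-Z$ we have $M(0)\ge10H$, hence $M\ge1$ on $[-2,2]$. So
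this part is covered by the case $k-1$, with a constant depending on $h$. On
the support of $Z$ we have
\begin{equation}\label{e9}
|q^{(i)}(t_0)|\le20Hh^{k-i}\quad(1\le i<k),\qquad M\le160H .
\end{equation}

{\it Normalization.} Let $\rho$ be the reciprocal of a large integer, to be
chosen depending on $d,k,p$ only. Call the data {\it normalized} if they
satisfy the hypotheses with $B_1=160B^2$ in place of $B$, and
$|q^{(k)}-1|\le\rho^k$ for $\xi\in\Omega$, $|t|\le 2$.

It is enough to consider normalized data. Indeed, split $\chi$ by a partition
of unity into pieces of a small constant length $2h$, and use the previous
step with $H=B$. If $h<1/(20B^2)$, then \eqref{e8} and \eqref{e9} give
$1/B\le|q_h^{(k)}(0)|\le B$ on the part that remains. Also
$|q_h^{(k+1)}|\le Bh$. Split the input into $O(1)$ pieces by a fine partition
of unity in the variable $q_h^{(k)}(0)$, which is a linear function of $\xi$.
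If $h$ is small enough, then on each piece
$|q_h^{(k)}-\kappa|\le\rho^k|\kappa|$ for a constant $\kappa$ with
$1/B\le|\kappa|\le B$. Taking complex conjugates, we may assume $\kappa>0$.
The piece is then normalized, with $\kappa N_h$ in place of $N$.

{\it The iteration.} Let $\Theta(N)$ be the best constant in the required
inequality for normalized data with this $N$. It is bounded when $N$ is
bounded. Split $\chi$ by a partition of unity into pieces centred at the points
$t_j=j\rho$, and apply the splitting with $h=\rho$ and $H=2$, obtaining
multipliers $Z_j$. The parts with $1-Z_j$ are handled by the case $k-1$. The
parts $F_j$ with $Z_j$ are normalized after rescaling, by \eqref{e9}.

Take $m=k-1$. On the spectrum of $F_j$, Taylor's formula gives
$$\big(q'(0),\ldots,q^{(k-1)}(0)\big)=\mm(t_j)+\sum_{r=1}^{m}(-1)^r
q^{(k-r)}(t_j)\,\mm^{(r)}(t_j)+O(\rho^k).$$
By \eqref{e9} this point lies in the box \eqref{e6}, so \eqref{e7} applies to
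$\sum F_j$.

The $p$th powers of the norms of the rescaled inputs add up to
$O(\rho^{-e})$ times the $p$th power of the original norm. In case (b) this is
clear. In case (a) note that $|q^{(k-1)}(0)+t_j|\le C\rho$ on the spectrum of
$Z_jf$. The multipliers $\beta((q^{(k-1)}(0)+t_j)/(C\rho))$ have bounded
overlap and are bounded on $L^\infty$. Interpolation between $L^2$ and
$L^\infty$ gives $\sum_j\|Z_jf\|_p^p\ls\|f\|_p^p$.

Each $F_j$ carries a factor $\rho$ from the substitution. Collecting the powers
of $\rho$, we get the exponent
$$1+\frac{k(k-1)}2-\frac14-(k-e)-\frac{k-2}2-e=\frac{(k-2)^2}2-\frac14\ge\frac14 .$$
Therefore $\Theta(N)\le C_1+C_2\rho^{1/4}\,\Theta(\rho^{k-e}N)$, where $C_1$ is
independent of $N$, and $C_2$ depends only on $d,k,p$. If
$C_2\rho^{1/4}\le1/2$, it follows that $\Theta$ is bounded.
\end{proof}

Let $K\ge2$. We say that a pair of smooth maps $\ga,w\colon[-2,2]\to\rr^d$ is a
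{\it ribbon of type $K$} if, for all unit vectors $\xi,\nu$ and $|t|\le2$,
\begin{gather}
\max_{1\le i\le K}|\xi\cd\ga^{(i)}(t)|\gtrsim1,\label{e10}\\
\max_{0\le i\le K}|J_{\xi,\nu}^{(i)}(t)|\gtrsim\big(|\xi_d|\,|\xi\wedge\nu|\big)^K,
\label{e11}
\end{gather}
where $J_{\xi,\nu}=(\xi\cd\ga')(\nu\cd w)-(\nu\cd\ga')(\xi\cd w)$. From now on
the implicit constants may depend on $p$, on the constants in \eqref{e10} and
\eqref{e11}, and on bounds for finitely many derivatives of the data. We write
$X\lessapprox Y$ if $X\ls\si^{-C}Y$, where the exponent $C$ depends only on $d$
and $K$.

\begin{lemma}\label{l4}
Let $(\ga,w)$ be a ribbon of type $K$, and let $0<\si<1<R$. Suppose that the
functions $F_t\in L^2$ $(|t|\le1)$ satisfy $|F_t|\le1$ and have spectrum in
\begin{align*}
\Xi_t=\{\xi\colon\ &1/2\le|\xi|\le2,\quad|\xi_d|\ge\si,\quad
|\xi\cd\ga''(t)|\ge\si,\\
&|\xi\cd\ga'(t)|\le2/R,\quad|\xi\cd w(t)|\le2/R\}.
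\end{align*}
For intervals $\tau\subset[-1,1]$ put $F_\tau=\int_\tau F_t\,dt$, and let
$F=F_{[-1,1]}$ and $W=\sup_\tau\|F_\tau\|_2^2$. Then, for $p\ge2$,
$$\|F\|_p^p\lessapprox(\si^{p-2}+R^{-c})\,W,$$
where $c$ is the constant of Theorem \ref{t4}.
\end{lemma}
\begin{proof}
Since $\|F\|_p^p\ls W$, we may assume that $\si$ is small and that $R^c$
exceeds a large fixed power of $1/\si$. Let $E=\{|F|>\si\}$. It is enough to
prove that $\la_d(E)\lessapprox R^{-2c}W$.

First we show that $E$ is sparse. Covering $[-1,1]$ by $O(1/\si)$ intervals on
which $\xi\cd\ga''$ varies by at most $\si/4$, we see that
\begin{equation}\label{e12}
\la_1\{t\colon|\xi\cd\ga'(t)|\le\eta,\ |\xi\cd\ga''(t)|\ge\si/2\}
\ls\si^{-2}\eta\qquad(|\xi|\le3,\ \eta>0).
\end{equation}
Let $Q$ be a dyadic cube with centre $z$ and side $r\in[R^c,R]$. The spectrum
of $\psi_{z,r}F_t$ is within $1/r$ of $\Xi_t$. By \eqref{e12}, a given $\xi$
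belongs to it for a set of $t$ of measure $\lessapprox1/r$. The theorem of
Plancherel and the Cauchy--Schwarz inequality give
$\|\psi_{z,r}F\|_2^2\lessapprox r^{d-1}$. Now $|\nabla F|\ls1$ by Bernstein's
inequality, so $|F|\ge\si/2$ on a ball of radius $\gtrsim\si$ around each point
of $E$. Hence the number of unit dyadic cubes in $Q$ meeting $E$ is
$\lessapprox r^{d-1}$, and thus it is at most $r^{d-1/2}$. Let $\nu$ be the
field given by Theorem \ref{t4}.

Divide $[-1,1]$ into equal closed intervals $\tau$ of length about
$\si^{2K+1}$. Call $\tau$ {\it good} for $z\in E$ if
$|\nu(z)\cd\ga'|\ge\si^{2K}$ on $\tau$. The other intervals lie in the set
where $|\nu(z)\cd\ga'|\le2\si^{2K}$. By \eqref{e10} and van der Corput's
sublevel set estimate, their total length is $O(\si^2)$. Since $|F(z)|>\si$,
there is a good $\tau$ with $|F_\tau(z)|\ge\si^{2K+3}$. Let $E_\tau$ be the set
of those $z\in E$ for which $\tau$ is such an interval. It is enough to prove
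\begin{equation}\label{e13}
\|F_\tau\|_{L^2(E_\tau)}\ls R^{-c}\|F_\tau\|_2 .
\end{equation}

The spectrum of $F_\tau$ lies in the compact set $\Xi=\bigcup_{t\in\tau}\Xi_t$.
Choose a small constant $c_2$, and then a much smaller constant $c_3$. If $\xi$
is within $c_3\si^2$ of $\Xi$, then $|\xi\cd\ga''|\ge\si/2$ on the
$c_2\si$-neighbourhood of $\tau$, and $\xi\cd\ga'$ has a unique zero $t(\xi)$
there. The function $t(\xi)$ is smooth, its derivatives of order at most $K+2$
are $\lessapprox1$, and $|t(\xi)-t|\ls1/(\si R)$ for $\xi\in\Xi_t$,
$t\in\tau$. Put
$$P_0(\xi)=\xi\cd w(t(\xi)).$$
Then $|P_0|\lessapprox1/R$ on $\Xi$. Multiplying $P_0$ by a cutoff function and
by a fixed power $\si^C$, we obtain a function $P$ on $\rr^d$ such that
$P=\si^CP_0$ near $\Xi$, $|P|\le1/R$ on $\Xi$, and the derivatives of $P$ of
order at most $K+2$ are bounded by $1$.

It remains to check \eqref{e1}. Let $\xi\in\Xi$, $z\in E_\tau$, $\nu=\nu(z)$
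and $t_0=t(\xi)$. Then $\xi\cd\ga'(t_0)=0$ and
$|\nu\cd\ga'(t_0)|\ge\si^{2K}/2$, and therefore
$|\xi\wedge\nu|\gtrsim\si^{2K}$. For $t$ near $t_0$ put
$$h(t)=-\frac{\xi\cd\ga'(t)}{\nu\cd\ga'(t)}.$$
Then $h(t_0)=0$ and $t(\xi+h(t)\nu)=t$. Consequently,
$$J_{\xi,\nu}(t)=-(\nu\cd\ga'(t))\,P_0(\xi+h(t)\nu).$$
The derivatives of $h$ at $t_0$ of order at most $K$ are $\lessapprox1$. By
\eqref{e11} and the chain rule,
$$1\lessapprox\max_{i\le K}|J_{\xi,\nu}^{(i)}(t_0)|
\lessapprox\max_{k\le K}|\partial_\nu^kP(\xi)|.$$
This implies \eqref{e1}, and \eqref{e13} follows from Theorem \ref{t4}.
\end{proof}

\begin{lemma}\label{l5}
There are $\ep>0$ and $p\ge K^2$, depending only on $d$ and $K$, such that the
following hold with $\si=N^{-\ep}$ and
$H_N=\big(1-\beta(D_d/(\si N))\big)\Delta_N$.
\begin{enumerate}[{\rm (a)}]
\item Let $\Gamma\colon[-2,2]^2\to\rr^d$ be smooth, and suppose that the pairs
$(\Gamma(s,\cd),\partial_s\Gamma(s,\cd))$ are ribbons of type $K$, uniformly in
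$s$. Let $\chi$ be smooth and supported in $[-1,1]^2$, and put
$$Tf(z)=\iint f(z+\Gamma(s,t))\chi(s,t)\,ds\,dt .$$
If $|f|\le1$, then $\|TH_Nf\|_p^p\ls N^{-1-\ep/2}\|f\|_2^2$.
\item Let $(\ga,w)$ be a ribbon of type $K$, and let $\chi$ be smooth and
supported in $[-1,1]$. If $|f_t|\le1$, and $|\xi\cd\ga'(t)|\le1$ and
$|\xi\cd w(t)|\le1$ on the spectrum of $f_t$, then
$$\Big\|\int\chi(t)H_Nf_t\,dt\Big\|_p^p\ls N^{-1-\ep/2}\sup_t\|f_t\|_2^2 .$$
\end{enumerate}
\end{lemma}
\begin{proof}
We take $\ep\le1/4$ and put $R=N^{1/4}$. In case (a) write $\ga=\Gamma(s,\cd)$
and $w=\partial_s\Gamma(s,\cd)$. In both cases we split the integrand using
$\beta(\ga''(t)\cd D/(\si N))$. By \eqref{e10}, Lemma \ref{l3} applies to the
part containing this factor, with $k=K$ and $\Lambda=\si N$. It gives the
required bound, as $\omega=N^{-1-\ep/2}$. Consider the other part.

In case (b) this is $\int F_t\,dt$, where $|F_t|\ls1$ and the spectrum of $F_t$
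lies in $N\Xi_t$. Moreover, $|\xi\cd\ga'(t)|\le1$ on this spectrum. By
\eqref{e12} and the Cauchy--Schwarz inequality,
$W\lessapprox N^{-1}\sup_t\|f_t\|_2^2$.

In case (a) we insert the further factor
$\beta(R\,\xi\cd\ga'(t)/N)\,\beta(R\,\xi\cd w(t)/N)$ into the amplitude. On the
support of the error term the gradient of $\xi\cd\Gamma$ in $(s,t)$ has length
at least $N/R$. Each integration by parts gains $R^2/N$, so the multiplier of
the error is $O(1/N)$. The error operator is also bounded on $L^\infty$, and
so it contributes $O(N^{-2}\|f\|_2^2)$ to the $p$th power of the norm.

For fixed $s$ the main term is again $\int F_t\,dt$, where $|F_t|\ls1$ and the
spectrum of $F_t$ lies in $N\Xi_t$. For fixed $\xi$, the amplitude has
$t$-derivative $O(R)$, and its support has measure $\lessapprox1/R$ by
\eqref{e12}. So its total variation is $\lessapprox1$. Its support is covered by
$O(1/\si)$ intervals on which $|\xi\cd\ga''|\ge\si N/2$. By van der Corput's
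lemma, the multiplier of every $F_\tau$ is $\lessapprox N^{-1/2}$. Thus
$W\lessapprox N^{-1}\|f\|_2^2$.

In both cases Lemma \ref{l4}, after a dilation by $N$, gives the required
inequality with the factor $\si^{-C}(\si^{p-2}+N^{-c/4})N^{-1}$, where $C$
depends only on $d$ and $K$. We choose $p\ge\max(K^2,C+3)$ and
$\ep\le c/(4C+4)$. Then this factor is $O(\si/N)$.
\end{proof}

The next lemma will provide the ribbons.

\begin{lemma}\label{l6}
Let $U\subset\rr^j$ be open and connected. Let $\Pi_a\colon\rr^l\to\rr^d$ be
linear maps depending analytically on $a\in U$, whose ranges together span
$\rr^d$. Let $\cV$ be the span of all bivectors $\Pi_au\wedge\Pi_av$. Then there
are analytic curves $a\colon\rr\to U$ and $u,v\colon\rr\to\rr^l$, and an
integer $K$, such that the derivatives at $t=0$ of orders $0,\ldots,K-1$ of
$$\Pi_{a(t)}u(t)\qquad\text{and}\qquad\Pi_{a(t)}u(t)\wedge\Pi_{a(t)}v(t)$$
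span $\rr^d$ and $\cV$, respectively. If $l=j$, then we can take $u=a'$.
\end{lemma}
\begin{proof}
By analyticity, the two spans do not change if we replace $U$ by a ball in $U$.
Choose finitely many triples $(a_i,u_i,v_i)$, with $a_i$ in this ball, such
that the vectors $\Pi_{a_i}u_i$ span $\rr^d$ and the bivectors
$\Pi_{a_i}u_i\wedge\Pi_{a_i}v_i$ span $\cV$. The ball is analytically
diffeomorphic to $\rr^j$. So polynomial interpolation gives analytic curves
with $(a,u,v)(i)=(a_i,u_i,v_i)$, and Hermite interpolation allows us to have
$u=a'$ if $l=j$. Finally, the values of an analytic curve span the same space
as its derivatives at one point.
\end{proof}

\begin{lemma}\label{l7}
Let $A$ be a connected analytic submanifold, and let $L=(L_1,L_2)$ be a linear
map to the plane. If $L|_A$ has rank at most $1$ everywhere and $L_1$ is not
constant on $A$, then $L(A)$ is covered by countably many graphs of $C^1$
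functions.
\end{lemma}
\begin{proof}
A point of rank $1$ has a neighbourhood whose image is an analytic arc. This
arc is not a vertical segment, since $L_1$ is not constant on any open subset
of $A$. So it has only isolated vertical tangents, and it is covered by
countably many $C^1$ graphs. The set of points of rank $0$ is locally defined
by analytic equations. Hence it is a countable union of connected analytic
submanifolds \cite{BM}, on each of which $L$ is constant. Its image is
therefore countable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Suppose that the shadow $L(A)$ is as in (iv). Then $L|_A$ has rank at most $1$.
If $L_1$ is constant on $A$, then $L(A)$ is a point. Otherwise Lemma \ref{l7}
and (S) apply. Thus (iv) implies (iii). We saw in Section \ref{s1} that (iii)
implies (i), and clearly (i) implies (ii).

Suppose that (iv) fails. We shall find a compact set $A_0\subset A$ such that,
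for every open $G\subset\rr^{n+1}$, the open set
$X(G)=\{x\colon A_0+(x,y)\subset G\text{ for some }y\}$ satisfies
\begin{equation}\label{e14}
\la_n(X(G))\ls\la_{n+1}(G).
\end{equation}
If $g\colon X\to\rr$ and $A+\graph g\subset G$, then $X\subset X(G)$. So
\eqref{e14} gives the last statement of the theorem, and shows that (ii) fails.

The set $A$ does not lie in a hyperplane $y=b\cd x+{\rm const}$, since then it
would have a shadow in a horizontal line. After a translation, its affine hull
is therefore $V\times\rr$ for a subspace $V\subset\rr^n$. If $V=\{0\}$, then
$A$ contains a vertical segment, and \eqref{e14} follows from Fubini's theorem.
Otherwise (iv) also fails inside $V\times\rr$, and by Fubini's theorem it is
enough to prove \eqref{e14} there. So we may assume that $A$ affinely spans
$\rr^d$, where $d=n+1\ge2$.

Let $\Phi\colon U\to A$ be an analytic parametrization of a connected open part
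of $A$. By analyticity, the ranges of $\Pi_a=D\Phi(a)$ span $\rr^d$, and the
space $\cV$ of Lemma \ref{l6} is spanned by the tangent bivectors of $A$. Let
$\xi,\nu$ be independent vectors with $\xi_d\ne0$. The linear forms
$\xi,\nu$ span the same space as a pair $a\cd x$, $y-b\cd x$ with $a\ne0$, and
$a\cd x$ is not constant on $A$. As (iv) fails, Lemma \ref{l7} shows that this
pair has rank $2$ at some point of $A$. Thus the orthogonal projection
${\rm pr}_\cV(\xi\wedge\nu)$ is not zero. By the \L ojasiewicz inequality for
semialgebraic functions \cite[Corollary 2.6.7]{BCR}, there is a $K'$ such that
\begin{equation}\label{e15}
|{\rm pr}_\cV(\xi\wedge\nu)|\gtrsim\big(|\xi_d|\,|\xi\wedge\nu|\big)^{K'}
\qquad(|\xi|=|\nu|=1).
\end{equation}

Take $a$, $u=a'$, $v$ and $K\ge\max(K',2)$ from Lemma \ref{l6}, and put
$$\Gamma(s,t)=\Phi(a(t)+sv(t)).$$
The bivector $\partial_t\Gamma\wedge\partial_s\Gamma$ always belongs to $\cV$.
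Its $t$-derivatives of order less than $K$ span $\cV$ at the origin, and those
of $\partial_t\Gamma$ span $\rr^d$. By continuity, the same is true uniformly
near the origin. Since
$J_{\xi,\nu}=\langle\xi\wedge\nu,\partial_t\Gamma\wedge\partial_s\Gamma\rangle$,
it follows from \eqref{e15} that after a dilation of the parameters $\Gamma$
satisfies the hypothesis of Lemma \ref{l5}(a). Choose $\chi\ge0$ there with
integral $1$, and put $A_0=\Gamma([-1,1]^2)$.

For a function $F$ on $\rr^n\times\rr$ write $F^*(x)=\sup_y|F(x,y)|$. If
$|\xi_d|\le b$ on the spectrum of $F$, then $\|F^*\|_p^p\ls b\|F\|_p^p$ by
Bernstein's inequality. Let $0\le f\le1$ be a test function supported in $G$.
By Lemma \ref{l5}(a),
$$\|(TH_Nf)^*\|_p^p\ls N\cd N^{-1-\ep/2}\la_d(G).$$
On the spectrum of $(\Delta_N-H_N)f$ we have $|\xi_d|\le2\si N$. So Lemma
\ref{l3}(a) with $\Lambda=\infty$ gives
$$\|(T(\Delta_N-H_N)f)^*\|_p^p\ls\si N\cd N^{-1}\la_d(G).$$
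The low frequency part satisfies $\|(T\beta(|D|)f)^*\|_p^p\ls\la_d(G)$. Summing
the norms over $N$, we obtain $\|(Tf)^*\|_p^p\ls\la_d(G)$. If $f$ increases to
the indicator function of $G$, then $(Tf)^*$ increases to $1$ on $X(G)$. This
proves \eqref{e14}.
\end{proof}

\section{Proof of Theorems \ref{t2} and \ref{t3}}\label{s4}

We begin with two observations. Under the hypothesis of part (i) of either
theorem, the tangent spaces of $A$, or the kernels of $\pi_a$, span $\rr^d$.
Moreover, if $\cV$ is the span of the bivectors lying in these subspaces, then
${\rm pr}_\cV(\xi\wedge\nu)\ne0$ for all independent $\xi,\nu$. (For Theorem
\ref{t2} this follows from Sard's theorem.) By the compactness of the
Grassmannian, $|{\rm pr}_\cV(\xi\wedge\nu)|\gtrsim|\xi\wedge\nu|$. So the
ribbons obtained from Lemma \ref{l6} satisfy \eqref{e11} with any coordinate
$\xi_i$ in place of $\xi_d$. For large $N$ we have
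$$\Delta_N=\sum_{i=1}^d\big(1-\beta(D_i/(\si N))\big)\Delta_N
\prod_{l<i}\beta(D_l/(\si N)).$$
Therefore {\it for these ribbons Lemma \ref{l5} holds with $\Delta_N$ in place
of $H_N$.}

Let $\ep$ and $p$ be as in that lemma, and let $E$ be a Borel set with
$\dim E>d-1-\ep/2$. By Frostman's lemma \cite[Theorem 8.8]{Mat}, a compact
subset of $E$ carries a probability measure $\vartheta$ with
$\vartheta(B(x,r))\ls r^s$, where $s>d-1-\ep/2$. We may assume that $E$ is this
compact set. If the spectrum of $F$ lies in $|\xi|\ls N$, then $|F|^p$ is
dominated by its convolution with an $L^1$-normalized, rapidly decreasing bump
of width $1/N$. Hence
\begin{equation}\label{e16}
\Big|\int F\,d\vartheta\Big|^p\ls N^{d-s}\|F\|_p^p .
\end{equation}
Put $\eta=(s-d+1+\ep/2)/p>0$.

\begin{proof}[Proof of Theorem \ref{t2}]
(i) Construct $\Gamma$, $\chi$ and $T$ as in the proof of Theorem \ref{t1}. Let
$\mu$ be the image of $\chi\,ds\,dt$ under $\Gamma$. If $|f|\le1$ and $f$ is
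supported in a fixed ball, then Lemma \ref{l5}(a) and \eqref{e16} give
$$\Big|\int f\,\Delta_N(\mu*\vartheta)\Big|
=\Big|\int T\Delta_Nf\,d\vartheta\Big|\ls N^{-\eta}.$$
So the $L^1$ norms of the functions $\Delta_N(\mu*\vartheta)$ are summable on
every ball, and $\mu*\vartheta$ is absolutely continuous. It is a probability
measure carried by $A+E$, and thus $\la_d(A+E)>0$.

(ii) Suppose that $L(A)$ has area zero. After a change of coordinates in the
plane, either $L(A)$ is a point or Lemma \ref{l7} applies. By (S),
$L(A)+\graph\phi$ is null. The Borel set $E=L^{-1}(\graph\phi)$ can be
projected linearly onto $\rr^{d-1}$, so ${\cal H}^{d-1}(E)>0$. Finally, $A+E$
is contained in the null set $L^{-1}(L(A)+\graph\phi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
(i) Apply Lemma \ref{l6} to the orthogonal projections $\Pi_a$ onto
$\ker\pi_a$. For $b\in U$ and small $t$ put $b(t)=b+a(t)-a(0)$, and define
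$\ga$ and $w$ by
$$\ga(0)=0,\qquad\ga'(t)=\Pi_{b(t)}u(t),\qquad w(t)=\Pi_{b(t)}v(t).$$
The two spanning properties of Lemma \ref{l6} hold for these curves whenever a
certain analytic function of $b$, not vanishing at $b=a(0)$, is nonzero. So
they hold, with the same $K$, for all $b$ in an open set $U_0$ of full measure
in $U$. For $b\in U_0$ there is a $t_0>0$, which can be chosen locally
uniformly in $b$, such that $(\ga,w)$ is a ribbon of type $K$ after rescaling
$[-2t_0,2t_0]$ to $[-2,2]$. In particular, $\ep$ and $p$ do not depend on $b$.

Fix $b\in U_0$ and write $\pi^t=\pi_{b(t)}$. Let $\chi\ge0$ be smooth,
supported in $[-t_0,t_0]$, and positive inside this interval. Let $\psi_0\ge0$
be a Schwartz function that is positive on $E$ and has a sufficiently small
spectrum. For a measurable family of functions $h_t$ on $\rr^k$ with
$|h_t|\le1$, put
$$f_t=\psi_0\cd\big((\Delta_Nh_t)\circ\pi^t\big).$$
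The second factor is constant in the directions $\ga'(t)$ and $w(t)$, and has
frequencies comparable to $N$. Hence, for large $N$, the function $f_t$ is a
sum of $O(1)$ terms $\Delta_{N'}f_t$ with $N'$ comparable to $N$. Up to a
constant factor it satisfies the hypotheses of Lemma \ref{l5}(b), and
$\|f_t\|_2\ls1$. By that lemma and \eqref{e16},
$$\Big|\iint\chi(t)f_t\,dt\,d\vartheta\Big|\ls N^{-\eta}.$$
Let $\vartheta_t$ be the image of the measure $\psi_0\vartheta$ under $\pi^t$.
Taking $h_t$ to be the sign of $\Delta_N\vartheta_t$, we get
$\int\chi(t)\|\Delta_N\vartheta_t\|_1\,dt\ls N^{-\eta}$. Summing over $N$, we
find that $\vartheta_t$ is absolutely continuous for a.e.\ $|t|<t_0$. Thus
$\la_k(\pi_{b(t)}E)>0$ for these $t$.

The set $Y=\{a\colon\la_k(\pi_aE)=0\}$ is Borel, since $E$ is compact. We have
shown that if $B\subset U_0$ is a small ball, then for every $b\in B$ and a.e.\
small $t$ the point $b+a(t)-a(0)$ is not in $Y$. By Fubini's theorem, $Y$ meets
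the translate $B+a(t)-a(0)$ in a null set for some arbitrarily small $t$. Hence
$Y\cap B$ is null, and so is $Y$.

(ii) Suppose that $L(\ker\pi_a)\ne\rr^2$ for every $a$. Choose, measurably in
$a$, a unit vector $\theta_a\in\rr^2$ orthogonal to $L(\ker\pi_a)$. Let $C$ be
a purely unrectifiable compact plane set of positive finite length. By
Besicovitch's projection theorem \cite[Theorem 18.1]{Mat} and Fubini's theorem,
we can rotate $C$ so that the set $\theta_a\cd C$ is null for a.e.\ $a$. Let
$E$ be the intersection of $L^{-1}(C)$ with a large closed ball. Then
${\cal H}^{d-1}(E)>0$. The nonzero linear form $\theta_a\cd L$ factors through
$\pi_a$. So a nonzero linear form on $\rr^k$ maps $\pi_aE$ into
$\theta_a\cd C$, and $\la_k(\pi_aE)=0$ for a.e.\ $a$.
\end{proof}

\end{document}
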